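\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Blow-up rate for critical gKdV at arbitrary mass]{Lower bound beyond the self-similar rate for blow-up of the critical generalized KdV equation at arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q53, 35B44}
\keywords{Generalized KdV equation, singular solutions, blow-up rate, monotonicity formula}

\begin{document}

\begin{abstract}
We study the equation $u_t+(u_{xx}+u^5)_x=0$ for initial data in $H^1(\R)$ of any size. For every solution that blows up at a finite time $t^*$, we prove that
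$$
\limsup_{t\to t^*}\ \Big(\frac{t^*-t}{\log|\log(t^*-t)|}\Big)^{1/3}\|u_x(t)\|_{L^2}\ \ge\ c_*,
$$
where $c_*>0$ is a universal constant. Blow-up at the self-similar rate therefore never occurs in the energy space. This was known for masses close to that of the soliton, by a theorem of Martel and Merle (2002). The proof joins the lifespan argument of Cazenave and Weissler to a new monotonicity formula that requires no smallness of the solution.
\end{abstract}

\maketitle

\section{Introduction}

The generalized Korteweg--de Vries (gKdV) equations model long waves in a nonlinear dispersive medium. The lowest power for which they can form singularities is the quintic one:
\begin{equation}\label{gkdv}
u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\R),
\end{equation}
where $u$ is real valued. The mass and the energy
$$
M=\int u^2\,dx,\qquad E=\int \Big(u_x^2-\frac13u^6\Big)dx
$$
are conserved. The equation is called critical because its scaling $u\mapsto \ell^{1/2}u(\ell^3t,\ell x)$ preserves $M$.

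The Cauchy problem is locally wellposed, by the work of Kato \cite{K83} and of Kenig, Ponce and Vega \cite{KPV93}. The local theory and the scaling show that a solution with finite maximal time $t^*$ satisfies
\begin{equation}\label{scal}
\|u_x(t)\|_{L^2}\ge c(M)\,(t^*-t)^{-1/3}.
\end{equation}
A basic question is whether this \emph{self-similar rate} can be attained. Exact self-similar solutions of the equation exist \cite{BW99}, but they lie outside the energy space. For powers slightly larger than five, self-similar blow-up does occur in $H^1$ and is stable \cite{Ko15}, \cite{L16}.

Much is known near the soliton $Q=3^{1/4}(\cosh 2x)^{-1/2}$. Solutions with $M<\int Q^2$ are global \cite{W83}. In the range
\begin{equation}\label{near}
\int Q^2\le M\le \int Q^2+\alpha_0,\qquad \alpha_0\ll1,
\end{equation}
blow-up was established in \cite{M01}, \cite{MM02b}, and Martel and Merle \cite{MM02a} answered the question by proving that $(t^*-t)^{1/3}\|u_x(t)\|_{L^2}\to\infty$. The stable rate $(t^*-t)^{-1}$ was identified in \cite{MMR14}. Other rates $(t^*-t)^{-\nu}$ were constructed in \cite{MMR15}, \cite{MP24}, \cite{MP26}, the smallest exponent being $\nu=2/5$. These results rest on the fact that, under \eqref{near}, a solution with a large gradient is close to a rescaled soliton.

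For larger masses there is no such description. Particular solutions with several bubbles have been constructed \cite{CM18}, but to our knowledge nothing beyond \eqref{scal} has been proved for general solutions. For the mass critical Schr\"odinger equation, a log-log correction to the self-similar rate was predicted formally (see \cite{LPSS88}) and proved to be a lower bound near the ground state by Merle and Rapha\"el \cite{MR06}. Kwak and Kwon \cite{KK26} recently improved on the self-similar bound for that equation without restriction on the mass, and obtained the log-log correction for radial solutions.

Here we answer the question for \eqref{gkdv} at every mass. A preliminary step uses the scheme that Colliander, Czubak and Sulem \cite{CCS13} applied to the Zakharov system, and which originates with Weissler \cite{W81} and Cazenave and Weissler \cite{CW90}: find how a time span depends on the size of the solution, and invert the relation. Applied to the local theory, it gives concentration of mass at the self-similar scale. A monotonicity formula in self-similar variables then bounds the time during which a concentrated solution can keep its gradient below a level $K$, and gives the following result.

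\begin{theorem}\label{main}
There is a universal constant $c_*>0$ with the following property. Let $u$ be any $H^1$ solution of \eqref{gkdv} that blows up at a finite time $t^*$. Then
\begin{equation}\label{limsup}
\limsup_{t\to t^*}\ \Big(\frac{t^*-t}{\log|\log(t^*-t)|}\Big)^{1/3}\|u_x(t)\|_{L^2}\ge c_* .
\end{equation}
More precisely, there are $t_\sharp<t^*$ and $\Theta_0=\Theta_0(M)$ such that, whenever $t_\sharp\le t_0<t_1<t^*$ and $\Theta=\frac{t^*-t_0}{t^*-t_1}\ge\Theta_0$,
\begin{equation}\label{window}
\max_{t_0\le t\le t_1}\,(t^*-t)^{1/3}\|u_x(t)\|_{L^2}\ge c_*(\log\log\Theta)^{1/3}.
\end{equation}
In particular, no such solution satisfies $\|u_x(t)\|_{L^2}=O((t^*-t)^{-1/3})$.
\end{theorem}

\begin{remark}
No condition is imposed on the mass, the energy, the decay of $u_0$ or the number of blow-up points. We do not claim that the double logarithm is optimal. Also, the bound is reached in every long window of time, rather than at every time. Thus, under \eqref{near}, the theorem adds a rate to the result of \cite{MM02a} but does not contain its full limit.
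\end{remark}

\begin{remark}
By Lemma \ref{l:conc} and H\"older's inequality, $\|u(t)\|_{L^p}\ge c(M)\|u_x(t)\|_{L^2}^{1/2-1/p}$ near $t^*$. The self-similar rate is therefore also excluded in each $L^p$, $2<p\le\infty$.
\end{remark}

\begin{remark}
We construct a bounded functional that increases by at least $e^{-CK^3}$ per unit of self-similar time. The principle that an exponentially small leak of mass at each scale produces a double logarithm comes from the Schr\"odinger theory \cite{MR06}. The functional is built on the identities of Kato \cite{K83}, and combinations of localized mass and energy are used near the soliton in \cite{MMR14}. Our weight is suggested by the Carleman estimates of \cite{KPV02}, \cite{EKPV07}. The new ingredients are the identity \eqref{ident} and the nonlinear Hardy inequality \eqref{hardy}, which takes the place of \eqref{near}.
\end{remark}

The paper is arranged as follows. Section 2 collects the consequences of the local theory and introduces the weights. In Section 3 we estimate the nonlinear terms and obtain the monotonicity formula, with explicit dependence on the size of the gradient. In Section 4 we choose a point of concentration, integrate the formula and deduce Theorem \ref{main}.

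\section{Preliminary estimates}

We use the local theory of \cite{KPV93} in the following form. For each $A>0$ there is $\tau(A)>0$ such that data with $\|u_0\|_{H^1}\le A$ generate a solution in $C([0,\tau(A)];H^1)$, unique in a suitable subspace, which conserves $M$ and $E$. On compact subintervals of its maximal interval, the solution depends continuously on $u_0$ in $H^1$. Higher Sobolev regularity persists. In particular, on such subintervals each solution is a limit in $C_tH^1$ of \emph{smooth} solutions, meaning solutions that belong to every $H^m$.

On a bounded interval $I$ we have $\|f\|_{L^\infty}^2\le |I|^{-1}\|f\|_{L^2}^2+2\|f\|_{L^2}\|f'\|_{L^2}$, and hence
\begin{equation}\label{gn}
\int_I f^6\le 8\Big(\int_I f^2\Big)^2\int_I\big(f'^2+|I|^{-2}f^2\big).
\end{equation}
Set
$$
\lambda(t)=(3(t^*-t))^{1/3},\qquad\text{so that}\qquad \lambda_t=-\lambda^{-2}.
$$

\begin{lemma}\label{l:conc}
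Let $u$ blow up at $t^*<\infty$. There are $t_\sharp<t^*$ and a constant $C_M\ge1$ depending only on $M$ such that, for $t_\sharp\le t<t^*$,
\begin{equation}\label{six}
2\int u_x^2\le\int u^6\le4\int u_x^2,
\end{equation}
and $\int_Iu^2>\frac13$ for some interval $I$ with $|I|\le C_M\lambda(t)$.
\end{lemma}

\begin{proof}
Rescaling $u(t)$ with $\ell=\|u_x(t)\|_{L^2}^{-1}$ gives data of $H^1$ norm $\sqrt{M+1}$. Since $u$ cannot be continued to $t^*$, we have $t^*-t\ge\tau(\sqrt{M+1})\|u_x(t)\|_{L^2}^{-3}$, which is \eqref{scal}. In particular $|E|\le\frac13\int u_x^2$ near $t^*$, and this gives \eqref{six}.

Cut $\R$ into intervals of length $\sqrt M/\|u_x(t)\|_{L^2}$, which is at most $C_M\lambda(t)$ by \eqref{scal}. If each had mass at most $\frac13$, summing \eqref{gn} would give $\int u^6\le\frac{16}9\int u_x^2$, contrary to \eqref{six}.
\end{proof}

For a smooth solution and a function $\chi(x)$ that is bounded together with its derivatives, integration by parts gives Kato's identities
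\begin{align}
\frac d{dt}\int\chi u^2&=\int\chi'\Big(\frac53u^6-3u_x^2\Big)+\chi'''u^2,\label{kato1}\\
\frac d{dt}\int\chi\Big(u_x^2-\frac{u^6}3\Big)&=\int\chi'\Big(10u^4u_x^2-(u_{xx}+u^5)^2-2u_{xx}^2\Big)+\chi'''u_x^2.\label{kato2}
\end{align}
Given $x_0\in\R$, we pass to the self-similar variables
\begin{equation}\label{ss}
s=-\log\lambda(t),\qquad v(s,y)=\lambda^{1/2}u(t,x_0+\lambda y).
\end{equation}
If $y\chi'(y)$ is also bounded, then \eqref{kato1} and \eqref{kato2} hold for $v$ in the variables $(s,y)$, with the respective additional terms
\begin{equation}\label{extra}
\int y\chi'v^2\qquad\text{and}\qquad\int(y\chi'-2\chi)\Big(v_y^2-\frac{v^6}3\Big)
\end{equation}
on the right. To see this, differentiate $\int\chi(\frac{x-x_0}\lambda)u^2\,dx$ and $\lambda^2\int\chi(\frac{x-x_0}\lambda)(u_x^2-\frac13u^6)\,dx$.

We now define the weights. They depend on a small absolute constant $\eps>0$ and a large parameter $\rho$. Let $R=20\rho/\eps$ and
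\begin{gather*}
\beta(y)=\big(1+\eps\log(1+e^{R-y})\big)^{1/2},\qquad h=\beta-2,\qquad \delta=\frac1{2\beta},\\
w(y)=\exp\int_R^yh,\qquad B=y+h^2+h',\\
a(y)=\int_{-\infty}^yw,\qquad b(y)=\int_{-\infty}^y\Big(\frac B3+\delta\Big)w .
\end{gather*}
Thus $w'=hw$ and $yw+w''=Bw$. The following coefficients will appear:
$$
A_1=2a+3(h'-\delta)w,\qquad A_0=\Big(B\delta-\frac13hB'-\frac23B''+2h\delta'+\delta''\Big)w .
$$
The number $\eps$ is fixed in the next lemma. Constants in $O(\cdot)$ are absolute. The constants $c$, $C$ and those implicit in $\lesssim$ and $\sim$ may depend on $\eps$, but on nothing else.

\begin{lemma}\label{l:w}
If $\eps$ is small enough, then the following hold for all large $\rho$.

\noindent{\rm(i)} On $\R$, the function $\beta$ is decreasing, $\beta\ge\max(1,|h|)$, $|\beta'|\le\frac1{10}$, and
$$
a\ge w/\beta,\qquad A_1\ge a/4,\qquad \beta^2+|B|+|A_0|/w\lesssim\rho+|y| .
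$$
{\rm(ii)} On $[-\rho,\infty)$,
$$
B\ge\frac9{10}\beta^2+\frac\rho2,\qquad |B'|\le2,\qquad A_0\ge\frac{wB}{10\beta},
$$
and $k^2:=\frac B3-\frac{h^2}4-\frac{h'}2$ satisfies $\frac B{18}\le k^2\le B$ and $0\le(k^2)'\le1$.

\noindent{\rm(iii)} We have $a\lesssim w$ on $(-\infty,R]$ and $a\sim1$ on $[R,\infty)$. On $\R$, $w\lesssim 1$ and $|b|\lesssim\rho$.

\noindent{\rm(iv)} Let $\omega=w(-\rho/2)$. Then $w\ge\omega$ on $[-\rho/2,\rho/2]$, $|y|w(y)\le\rho\, w(-\rho)$ for $y\le-\rho$, and
$$
\omega\ge e^{-C\rho^{3/2}},\qquad w(-\rho)\le e^{-\rho^{3/2}}\omega .
$$
\end{lemma}

\begin{proof}
We have $\eps(R-y)_+\le\beta^2-1\le\eps(R-y)_++\eps$, and the first three derivatives of $\beta^2$ are $O(\eps)$. Hence $\beta',\beta'',\beta'''$ are $O(\eps/\beta)$, and
\begin{equation}\label{Bder}
B'=1+O(\eps),\qquad B''=O(\eps),\qquad A_0=\Big(\frac B{2\beta}-\frac h3+O(\eps\beta)\Big)w .
\end{equation}
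Since $(w/\beta)'=(1-2/\beta-\beta'/\beta^2)w\le w$, we get $a\ge w/\beta$. Consequently $A_1=2a-(\frac32+O(\eps))w/\beta\ge a/4$. The rest of (i) is immediate.

For $y\ge-\rho$, the inequality $\frac1{100}\beta^2-4\beta\ge-400$ gives
$$
B-\frac9{10}\beta^2=y+\frac{\beta^2}{10}-4\beta+4+h'\ge y+\frac{9\eps}{100}(R-y)-400\ge\frac45\rho-400\ge\frac\rho2 .
$$
Then \eqref{Bder} yields $A_0\ge(\frac12-\frac{10}{27}+O(\eps))wB/\beta\ge wB/(10\beta)$. As $h'\le0$, we have $k^2\ge(\frac13-\frac5{18})B=\frac B{18}$. Moreover $k^2\le\frac B3+O(\eps)$ and $(k^2)'=\frac13+O(\eps)$. This proves (ii).

As functions of $y-R$, the weights $h,w,a$ do not depend on $\rho$. Since $h\to+\infty$ at $-\infty$ and $h\to-1$ at $+\infty$, we obtain the bounds on $a$, and also $w\lesssim e^{-|y-R|/2}$. With (i), this gives $|b|\lesssim\rho$.

Finally, $h\ge\sqrt{10\rho}-2\ge2\sqrt\rho$ for $y\le\rho/2$, while $h\lesssim\sqrt\rho$ on $[-\rho,R]$. Integrating these bounds proves (iv).
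\end{proof}

\section{Nonlinear estimates}

We study the functional
\begin{equation}\label{F}
\cF(v)=\int b\,v^2\,dy-\int a\Big(v_y^2-\frac{v^6}3\Big)dy .
\end{equation}
The weight $b$ was chosen so that the leading quadratic part of the derivative of $\cF$ is a square. It involves the operator
$$
\cL v=v_{yy}+hv_y+\frac B3v=\frac1w(wv_y)_y+\frac B3v .
$$

\begin{lemma}\label{l:id}
If $v$ is obtained from a smooth solution by \eqref{ss}, then
\begin{equation}\label{ident}
\begin{split}
\frac{d\cF}{ds}={}&\int w\big(3(\cL v)^2+4v^5\cL v+v^{10}\big)+\int\big(A_1v_y^2+A_0v^2\big)\\
&+\int\Big(\frac53\delta w-\frac49Bw-\frac23a\Big)v^6 .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma=\frac B3+\delta$, so that $b'=\gamma w$. By \eqref{kato1}, \eqref{kato2} and \eqref{extra}, the quadratic terms of $d\cF/ds$ are
$$
\int3wv_{yy}^2+(2a-Bw-3\gamma w)v_y^2+(B\gamma+2h\gamma'+\gamma'')wv^2 .
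$$
On the other hand, expanding and integrating by parts,
$$
3\int w(\cL v)^2=\int3wv_{yy}^2-(3h'+2B)wv_y^2+\Big(\frac{B^2}3+hB'+B''\Big)wv^2 .
$$
The difference of these two expressions is $\int A_1v_y^2+A_0v^2$. The remaining terms of $d\cF/ds$ are
$$
\int\Big(\frac53\gamma w+\frac13yw-\frac23a\Big)v^6+\int w\big(2v^5v_{yy}+v^{10}-10v^4v_y^2\big).
$$
We substitute successively
\begin{align*}
2\int wv^5v_{yy}&=-10\int wv^4v_y^2+\frac13\int w''v^6,\\
-20\int wv^4v_y^2&=4\int wv^5\cL v-\frac43\int Bwv^6 .
\end{align*}
The coefficient of $Bwv^6$ becomes $\frac59+\frac13-\frac43=-\frac49$, and \eqref{ident} follows.
\end{proof}

The main difficulty is to absorb $\int Bwv^6$ into
$$
\cD(v)=\int_{-\rho}^\infty w\Big((\cL v)^2+\frac{v_y^2+Bv^2}\beta\Big)dy,
$$
although $v$ may have large amplitude and large mass. Two properties of $\cL$ make this possible. Solutions of $\cL v=0$ oscillate with frequency $k\gtrsim\sqrt\rho$, so they carry little mass when $\int v_y^2\ll\rho$. They also behave like $w^{-1/2}$, so that $wv^6$ decreases where $w$ increases.

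\begin{lemma}\label{l:hardy}
Let $0<\eta\le1$, and let $v\in H^2(\R)$ satisfy $\int(v_y^2+v^6)\le\eta^2\rho$. Then
\begin{equation}\label{hardy}
\int_{-\rho}^\infty Bwv^6\lesssim\eta\,\cD(v)+\rho^2w(-\rho).
\end{equation}
\end{lemma}

\begin{proof}
We work on $[-\rho,\infty)$. The function $f=\sqrt w\,v$ satisfies $f''+k^2f=\sqrt w\,\cL v$. Its amplitude $g=(f^2+k^{-2}f'^2)^{1/2}$ is locally absolutely continuous, and
$$
(g^2)'=2k^{-2}f'\sqrt w\,\cL v-(k^2)'k^{-4}f'^2 .
$$
By Lemma \ref{l:w}(ii), almost everywhere,
\begin{equation}\label{gprime}
g'\le k^{-1}\sqrt w\,|\cL v|,\qquad |g'|\le k^{-1}\sqrt w\,|\cL v|+g .
\end{equation}
Let $N=g/\sqrt w$, so that $N^2=v^2+k^{-2}(v_y+\frac h2v)^2$. Then
\begin{equation}\label{N}
v^2\le N^2\lesssim v^2+B^{-1}v_y^2,\qquad|N'|\lesssim B^{-1/2}|\cL v|+\beta N .
\end{equation}

Divide $[-\rho,\infty)$ into consecutive closed intervals $I_0,I_1,\dots$ with $\int_{I_j}\beta=1$. The logarithmic derivatives of $w,\beta,B$ are bounded by $\beta$, so each of these functions varies by at most a factor $e$ on $I_j$. Denote by $w_j,\beta_j,B_j$ their values at the left endpoint, and put
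$$
m_j=\int_{I_j}N^2,\qquad d_j=\int_{I_j}(\cL v)^2 .
$$
Note that $|I_j|\sim\beta_j^{-1}\gtrsim B_j^{-1/2}$ and $\sum w_jd_j\lesssim\cD(v)$.

\smallskip
\noindent\emph{Step 1: the mass on one interval.} We claim that
\begin{equation}\label{mj}
m_j\lesssim\eta^2+B_j^{-2}d_j .
\end{equation}
Cut $I_j$ into intervals $J$ with $|J|\sim B_j^{-1/2}$. On each, choose $0\le\chi\in C_c^1(J)$ with $\int\chi=1$, $\chi\lesssim|J|^{-1}$ and $|\chi'|\lesssim|J|^{-2}$. For some $y_J\in J$,
$$
\frac{v(y_J)}3\int\chi B=\frac13\int\chi Bv=\int\chi\,\cL v+\int(\chi'-h\chi)v_y .
$$
Using $|h|\lesssim B_j^{1/2}$ and the Cauchy--Schwarz inequality, we obtain
$$
\int_Jv^2\le2|J|v(y_J)^2+2|J|^2\int_Jv_y^2\lesssim B_j^{-2}\int_J(\cL v)^2+B_j^{-1}\int_Jv_y^2 .
$$
Sum over $J$, and use \eqref{N} together with $\int v_y^2\le\eta^2\rho\le2\eta^2B_j$. This gives \eqref{mj}.

\smallskip
\noindent\emph{Step 2: heavy and light intervals.} Call $j$ \emph{heavy} if $d_j\ge\eta B_j^2$, and \emph{light} otherwise. For heavy $j$, the hypothesis and \eqref{mj} give
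\begin{equation}\label{heavy}
B_j\int_{I_j}v^6\le2\eta^2B_j^2\le2\eta d_j,\qquad m_j\lesssim B_j^{-2}d_j .
\end{equation}
For light $j$ we have $m_j\lesssim\eta$. Applying \eqref{gn} to $N$ and using \eqref{N},
$$
B_j\int_{I_j}v^6\lesssim\eta^2d_j+B_j\beta_j^2m_j^3 .
$$
It remains to bound the sum of $w_jB_j\beta_j^2m_j^3$ over light $j$.

If $\beta\le4$ somewhere on $I_j$, this term is $\lesssim\eta^2\int_{I_j}w\beta^{-1}(v_y^2+Bv^2)$ by \eqref{N}. Such terms therefore sum to $\lesssim\eta^2\cD(v)$. The other indices form an initial segment $0\le j\le j_*$. The corresponding intervals lie in $[-\rho,R]$, where $B\sim\rho$. For these $j$, set $W_j=w_j\beta_j^2$, and let $Z_j=W_jm_j^3$ if $j$ is light and $Z_j=0$ if $j$ is heavy. It suffices to prove
\begin{equation}\label{Z}
\rho\sum_{j\le j_*}Z_j\lesssim\eta^2\cD(v)+\rho^2w(-\rho).
\end{equation}

\smallskip
\noindent\emph{Step 3: summation.} All indices below are at most $j_*$. Where $\beta>4$ we have $(\log(w\beta^2))'=\beta-2+2\beta'/\beta\ge\beta/3$. Hence
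\begin{equation}\label{W}
W_{j+1}\ge e^{1/3}W_j .
\end{equation}
Put $G_j=(W_jm_j)^{1/2}$ and $p_j=(w_jd_j/\rho)^{1/2}$. The number $G_j^2$ is comparable to the mean of $\beta g^2$ over $I_j$. Since $\beta$ decreases, \eqref{gprime} gives $(\sqrt\beta\,g)'\le k^{-1}\sqrt{\beta w}\,|\cL v|$, and the integral of the right side over $I_l$ is $\lesssim p_l$. We integrate from a minimum point of $\beta g^2$ in $I_i$ to an arbitrary point of $I_j$. Together with \eqref{heavy}, this yields a constant $C_1\ge1$ such that
$$
G_j\le C_1\Big(G_i+\sum_{l=i}^jp_l\Big)\quad\text{for }i<j,\qquad G_i\le C_1p_i\quad\text{for heavy }i .
$$

Fix an integer $n$ with $(2C_1)^6e^{-2n/3}\le\frac12$. Let $j\ge n$ be light, and write $P_j=p_{j-n}+\dots+p_j$. If $G_{j-n}\le C_1P_j$, then $G_j\lesssim P_j$, so $Z_j=m_j^2G_j^2\lesssim\eta^2P_j^2$. Otherwise $j-n$ is light and $G_j\le2C_1G_{j-n}$. In that case \eqref{W} gives
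$$
Z_j=\frac{G_j^6}{W_j^2}\le(2C_1)^6e^{-2n/3}\frac{G_{j-n}^6}{W_{j-n}^2}\le\frac12Z_{j-n}.
$$
Thus $Z_j\le\frac12Z_{j-n}+C\eta^2P_j^2$ for every $j\ge n$. For $j<n$ we have $Z_j\lesssim W_j\lesssim\rho\,w(-\rho)$. Summing over the finite range of $j$ and using $\rho\sum p_j^2\lesssim\cD(v)$, we obtain \eqref{Z}.
\end{proof}

We can now state the monotonicity formula. Its only condition on the distribution of mass concerns the region to the right of $R$.

\begin{lemma}\label{l:mono}
There are absolute constants $\eta\in(0,1)$ and $\kappa\in(0,\frac16)$ such that the following holds for all large $\rho$ and all $Y>0$. Let $v$ be obtained from a smooth solution by \eqref{ss}. Suppose that at time $s$
\begin{equation}\label{hyp}
\int(v_y^2+v^6)\le\eta^2\rho,\qquad\sup_{z\ge R}\int_z^{z+Y}v^2\le4\kappa .
\end{equation}
Then, at that time,
\begin{equation}\label{mono}
\frac{d\cF}{ds}\ge c\,\omega\int_{|y|\le\rho/2}v^2-C\Big(1+\int v^2\Big)\big(\rho^2e^{-\rho^{3/2}}\omega+Y^{-2}\big).
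\end{equation}
\end{lemma}

\begin{proof}
We have $\|v\|_{L^\infty}^4\le2\int|v^3v_y|\le\rho$. We use this in \eqref{ident}, together with $A_1\ge a/4$ and $3p^2+4pq+q^2\ge p^2-q^2$, and find
$$
\frac{d\cF}{ds}\ge\int\Big(w(\cL v)^2+\frac a4v_y^2+A_0v^2\Big)-\int\big((\rho+|B|)w+a\big)v^6 .
$$
We split the line into
$$
\text{Region 1: }\{y\le-\rho\},\qquad\text{Region 2: }\{y\ge-\rho\}.
$$

In Region 1, Lemma \ref{l:w} gives $|A_0|+(\rho+|B|)w+a\lesssim\rho\,w(-\rho)$. Its contribution is thus at least $-C\rho\,w(-\rho)(\rho+\int v^2)$.

In Region 2, the first integral is at least $\frac1{10}\cD(v)+\frac18\int_R^\infty av_y^2$, by Lemma \ref{l:w}(i) and (ii). For the second we use $\rho\le2B$ and Lemma \ref{l:w}(iii), which bound it by
$$
C\int_{-\rho}^\infty Bwv^6+C\int_R^\infty v^6 .
$$
Lemma \ref{l:hardy} applies to the first term. For the last one, we sum \eqref{gn} over intervals of length $Y$ and get
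$$
\int_R^\infty v^6\lesssim\kappa^2\int_R^\infty av_y^2+Y^{-2}\int v^2 .
$$
Fix $\eta$ and $\kappa$ small enough. The contribution of Region 2 is then at least
$$
\frac1{20}\cD(v)-C\rho^2w(-\rho)-CY^{-2}\int v^2 .
$$
Since $B/\beta\ge\frac9{10}$ in this region, \eqref{mono} follows from Lemma \ref{l:w}(iv).
\end{proof}

\section{Lower bound for the blow-up rate}

Let $u$ be an $H^1$ solution that blows up at $t^*<\infty$, and let $t_\sharp$ be given by Lemma \ref{l:conc}. We first bound the length of a window on which $u$ obeys a self-similar estimate.

\begin{lemma}\label{l:span}
There are a universal constant $C_*$ and a number $K_0=K_0(M)$ with the following property. If $K\ge K_0$, $t_\sharp\le t_0<t_1<t^*$, and
\begin{equation}\label{typeI}
\lambda(t)\|u_x(t)\|_{L^2}\le K\qquad\text{for }t_0\le t\le t_1,
\end{equation}
then
\begin{equation}\label{span}
\log\frac{t^*-t_0}{t^*-t_1}\le\exp(C_*K^3).
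\end{equation}
\end{lemma}

\begin{proof}
Take $\rho=\Lambda K^2$, where $\Lambda\ge10\eta^{-2}$ is an absolute constant fixed in Step 1. By increasing $K_0$, we may take $\rho$ as large as we wish in terms of $M$. Set
$$
S=\rho^2/\omega,\qquad Y=e^{S/4}.
$$
By Lemma \ref{l:w}, $\rho^2\lesssim S\le e^{C\rho^{3/2}}$.

\smallskip
\noindent\emph{Step 1: the mass moves slowly.} Let $t\in[t_0,t_1]$ and $r=\rho\lambda(t)/4$. For an interval $J$, let $J^+$ be its $r$-neighborhood. Choose $0\le\chi\le1$ equal to $1$ on $J$ and supported in $J^+$, with $|\chi'|\lesssim r^{-1}$ and $|\chi'''|\lesssim r^{-3}$. The identity \eqref{kato1} extends to $H^1$ solutions by approximation. By \eqref{six}, \eqref{typeI} and $\int_t^{t^*}\lambda^{-2}=\lambda(t)$,
$$
\Big|\int\chi u(t)^2-\int\chi u(t_1)^2\Big|\lesssim\frac{K^2\lambda(t)}r+\frac{M\lambda(t)^3}{r^3}\lesssim\frac1\Lambda+\frac M{\rho^3}.
$$
We fix $\Lambda$, and then take $\rho$ large, so that the left side is at most $\kappa/2$. Writing $\mu=u(t_1)^2dx$, we obtain
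\begin{equation}\label{move}
\int_Ju(t)^2\le\mu(J^+)+\frac\kappa2,\qquad\int_{J^+}u(t)^2\ge\mu(J)-\frac\kappa2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: choice of the center.} Let $q$ be the largest integer with $q\kappa<M$. Choose $\xi_1<\dots<\xi_q$ with $\mu((-\infty,\xi_i])=i\kappa$. We call the $q-1$ intervals $[\xi_i,\xi_{i+1}]$ \emph{cells}. Each cell has measure $\kappa$, and an interval containing at most one of the points $\xi_i$ has measure at most $2\kappa<\frac13$. Put
$$
r_j=C_M\lambda(t_1)e^{jS},\qquad 0\le j\le q .
$$
By Lemma \ref{l:conc} at time $t_1$, some cell has length at most $r_0$.

Among the $q$ ranges $(r_j,r_{j+1}]$, $0\le j<q$, at least one contains the length of no cell. Fix such a $j$. Let $x_0$ be the right endpoint of the rightmost cell of length at most $r_j$. Every cell to the right of $x_0$ is longer than $r_{j+1}$. Hence
\begin{equation}\label{center}
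\mu([x_0-r_j,x_0])\ge\kappa,\qquad\sup_{x\ge x_0}\mu([x,x+r_{j+1}])\le2\kappa .
\end{equation}

\smallskip
\noindent\emph{Step 3: integration of the monotonicity formula.} We claim that $\lambda(t_0)<r_q$. Suppose not. Then the times at which
$$
r_j\le\lambda(t)\le e^{S/2}r_j
$$
all belong to $[t_0,t_1]$. They correspond to an interval $[s_1,s_2]$ of length $S/2$. Define $v$ by \eqref{ss}, with the center $x_0$ just chosen. On $[s_1,s_2]$ we have
\begin{equation}\label{three}
\int(v_y^2+v^6)\le\frac{\eta^2\rho}2,\qquad\sup_{z\ge R}\int_z^{z+Y}v^2\le3\kappa,\qquad\int_{|y|\le\rho/2}v^2\ge\frac\kappa2 .
\end{equation}
Indeed, the first integral is at most $5K^2$ by \eqref{six} and \eqref{typeI}. The other two bounds follow from \eqref{move} and \eqref{center}. For the second, we use $R\ge\rho/4$ and $(Y+\rho/2)\lambda\le2e^{3S/4}r_j\le r_{j+1}$. For the third, we use $r_j+\rho\lambda/4\le\rho\lambda/2$.

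Approximate $u$ in $C([t_0,t_1];H^1)$ by smooth solutions, and rescale them with the same $x_0$ and $\lambda$. By \eqref{three}, they eventually satisfy \eqref{hyp} throughout $[s_1,s_2]$. We integrate \eqref{mono} and pass to the limit, which is possible because $\cF$ is continuous on $H^1$. Since $Y^{-2}\le2/S=2\omega\rho^{-2}$, the result is
$$
\cF(v(s_2))-\cF(v(s_1))\ge\frac{S\omega}2\Big(\frac{c\kappa}2-C(1+M)\big(\rho^2e^{-\rho^{3/2}}+\rho^{-2}\big)\Big)\ge\frac{c\kappa}8\rho^2 .
$$
On the other hand, Lemma \ref{l:w}(iii) and \eqref{three} give $|\cF(v(s))|\lesssim(1+M)\rho$ on $[s_1,s_2]$. These two bounds are incompatible for large $\rho$, and the claim is proved.

It follows that
$$
\log\frac{t^*-t_0}{t^*-t_1}=3\log\frac{\lambda(t_0)}{\lambda(t_1)}\le3\log C_M+\frac{3M}\kappa\exp(C\Lambda^{3/2}K^3).
$$
For $K_0(M)$ large, this gives \eqref{span} with $C_*=C\Lambda^{3/2}+1$.
\end{proof}

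It remains to invert \eqref{span}. Given $t_0$, $t_1$ and $\Theta$ as in Theorem \ref{main}, choose
$$
K=\Big(\frac{\log\log\Theta}{2C_*}\Big)^{1/3}.
$$
Then $K\ge K_0$ if $\Theta_0(M)$ is large enough. If \eqref{typeI} held, \eqref{span} would give $\log\Theta\le(\log\Theta)^{1/2}$, which is false. So $\lambda(t)\|u_x(t)\|_{L^2}>K$ for some $t\in[t_0,t_1]$. This is \eqref{window}, with $c_*=(6C_*)^{-1/3}$.

Finally, let $t_0\to t^*$ and define $t_1$ by $t^*-t_1=(t^*-t_0)^2$. For all $t\in[t_0,t_1]$,
$$
\log\log\Theta=\log|\log(t^*-t_0)|\ge\log|\log(t^*-t)|-\log2 .
$$
Thus \eqref{window} implies \eqref{limsup}, and Theorem \ref{main} is proved.

\begin{thebibliography}{99}

\bibitem{BW99} J.~L. Bona and F.~B. Weissler, \emph{Similarity solutions of the generalized Korteweg--de Vries equation}, Math. Proc. Cambridge Philos. Soc. 127 (1999).

\bibitem{CW90} T. Cazenave and F.~B. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).

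\bibitem{CCS13} J. Colliander, M. Czubak and C. Sulem, \emph{Lower bound for the rate of blow-up of singular solutions of the Zakharov system in $\R^3$}, arXiv preprint, 2013.

\bibitem{CM18} V. Combet and Y. Martel, \emph{Construction of multibubble solutions for the critical gKdV equation}, SIAM J. Math. Anal. 50 (2018).

\bibitem{EKPV07} L. Escauriaza, C.~E. Kenig, G. Ponce and L. Vega, \emph{On uniqueness properties of solutions of the $k$-generalized KdV equations}, J. Funct. Anal. 244 (2007).

\bibitem{K83} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983.

\bibitem{KPV93} C.~E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{KPV02} C.~E. Kenig, G. Ponce and L. Vega, \emph{On the support of solutions to the generalized KdV equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).

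\bibitem{Ko15} H. Koch, \emph{Self-similar solutions to super-critical gKdV}, Nonlinearity 28 (2015).

\bibitem{KK26} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.

\bibitem{L16} Y. Lan, \emph{Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations}, Comm. Math. Phys. 345 (2016).

\bibitem{LPSS88} M.~J. Landman, G.~C. Papanicolaou, C. Sulem and P.-L. Sulem, \emph{Rate of blowup for solutions of the nonlinear Schr\"odinger equation at critical dimension}, Phys. Rev. A 38 (1988).

\bibitem{MM02a} Y. Martel and F. Merle, \emph{Stability of blow-up profile and lower bounds for blow-up rate for the critical generalized KdV equation}, Ann. of Math. 155 (2002).

\bibitem{MM02b} Y. Martel and F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002).

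\bibitem{MMR14} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton}, Acta Math. 212 (2014).

\bibitem{MMR15} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).

\bibitem{MP24} Y. Martel and D. Pilod, \emph{Finite point blowup for the critical generalized Korteweg--de Vries equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 25 (2024).

\bibitem{MP26} Y. Martel and D. Pilod, \emph{Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation}, arXiv:2601.20801.

\bibitem{M01} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001).

\bibitem{MR06} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006).

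\bibitem{W83} M.~I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\bibitem{W81} F.~B. Weissler, \emph{Existence and non-existence of global solutions for a semilinear heat equation}, Israel J. Math. 38 (1981).

\end{thebibliography}

\end{document}
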